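\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Rea}{Re}

\begin{document}
\title{The infimum of conformal eigenvalues on surfaces of odd Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

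\begin{abstract}
Let $M$ be a closed connected surface of odd Euler characteristic. We prove that in every conformal class on $M$ the supremum of the first positive Laplace eigenvalue over metrics of area $1$ is at least $12\pi$, with equality only on the projective plane. This completes the computation of the Friedlander--Nadirashvili invariants of closed surfaces and confirms a conjecture of Karpukhin and Medvedev.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article proves the two theorems below. For a closed connected surface $M$, let $\lambda_k(g)$ be the $k$-th positive eigenvalue of the Laplacian of a metric $g$, and put
$$\Lambda_k(M,[g])=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)\Area(M,\tilde g),\qquad I_k(M)=\inf_{[g]}\Lambda_k(M,[g]).$$

\begin{theorem}\label{theo.main}
Let $(M,g)$ be a closed connected Riemannian surface whose Euler characteristic $\chi(M)$ is odd. Then
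$$\Lambda_1(M,[g])\geq 12\pi,$$
and equality holds if and only if $M$ is the projective plane.
\end{theorem}

\begin{theorem}\label{theo.all}
For every closed connected surface $M$ and every $k\geq1$,
$$I_k(M)=\begin{cases}8\pi k&\text{if $\chi(M)$ is even,}\\ 8\pi k+4\pi&\text{if $\chi(M)$ is odd.}\end{cases}$$
In the odd case the infimum is attained if and only if $M=\RP$.
\end{theorem}

The even case and the upper bound in the odd case are due to Karpukhin and Medvedev \cite{KM}, and the value on $\RP$ is due to Karpukhin \cite{Ka}. The rest of Theorem~\ref{theo.all} follows from Theorem~\ref{theo.main} and the inequality $\Lambda_{k+1}\geq\Lambda_k+8\pi$ of Colbois and El Soufi \cite{CE}.

There are three reasons to consider this problem. The first is its history. Friedlander and Nadirashvili \cite{FN} introduced $I_1$, proved $I_1\geq8\pi$, and suggested that equality holds on all surfaces except $\RP$. Girouard \cite{Gi} confirmed this for the torus and the Klein bottle, and Petrides \cite{Pe} for orientable surfaces. For odd $\chi(M)<0$, Karpukhin and Medvedev showed $8\pi k<I_k(M)\leq8\pi k+4\pi$. They conjectured that the upper bound is the exact value and is not attained \cite[Section 1.3]{KM}. Theorem~\ref{theo.all} proves this conjecture. To our knowledge no explicit lower bound larger than $8\pi k$ was known for these surfaces.

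The second reason is topological. Two closed surfaces are cobordant if and only if their Euler characteristics have the same parity. Hence $I_k$ is a cobordism invariant of connected surfaces. This is the two-dimensional case of another conjecture in \cite{KM}. We do not treat higher dimensions, where cobordism theory was used by Jammes \cite{Ja} to bound $I_1$ from above.

The third reason is the inequality $2\int|H|^2\geq\Lambda_1$ of Li and Yau \cite{LY}. By Theorem~\ref{theo.main}, their bound $\int|H|^2\geq6\pi$ for projective planes in $\mR^n$ holds for all immersed closed surfaces of odd Euler characteristic, in any codimension. The Willmore energy of surfaces in non-trivial cobordism classes is also studied, by means of minimal fillings, by Bernstein and Ketover \cite{BK}.

The analytic part of the proof resembles an argument of Ammann and Jammes \cite{AJ}. They stretch a neighborhood of a point conformally into a long cylinder, on which cut-off functions cost almost nothing. They then show that no mass escapes along the cylinder, and they return to a closed manifold by removing a singularity. In their work the escape is prevented by a spectral gap on the cylinder. The Laplacian has no such gap, but we will see that a Morse index bound can replace it. This gives compactness for a min-max problem in which the conformal class varies and may degenerate (Section~\ref{sec.cyl}). If $\Lambda_1\leq12\pi$, we obtain a minimal surface in $\mS^N$ of odd Euler characteristic, area at most $6\pi$ and index at most $N+1$. An exact formula for the area in terms of the spectrum confines this surface to $\mS^4$, and there a harmonic spinor shows that it is a projective plane of area $6\pi$ (Section~\ref{sec.min}).

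The comparison of $\Lambda_1$ with a min-max energy of maps to a large sphere is an idea of Karpukhin and Stern \cite{KS}. Min-max constructions with varying conformal class appear in \cite{Zh}. Other sources are indicated where they are used.

\section{Preliminaries}

\subsection{Notations}
Throughout, $\mS^N\subset\mR^{N+1}$ is the unit sphere and $N\geq100$. For a smooth map $u:(M,g)\to\mS^N$ we set
$$E(g,u)=\int_M|du|^2\,dv^g\geq2\Area(u),$$
with equality for conformal $u$. We denote by $\fe_{g,u}$ and $\fm_u$ the push-forwards to $\mS^N$ of the energy density and of the area element of $u$. By $[u]$ we denote the image of $M$ as a flat $2$-cycle mod $2$ in $\mR^{N+1}$. Measures carry the weak topology and cycles the flat topology. A \emph{family} of maps or of pairs $(g,u)$ is parametrized by a compact manifold and is continuous in $C^\infty$.

For $z\in\mR^{N+1}$ with $|z|<1$, the map
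$$\gamma_z(y)=\frac{1-|z|^2}{|y-z|^2}\,(y-z)-z$$
is a M\"obius transformation of $\mS^N$ with conformal factor $(1-|z|^2)/|y-z|^2$.

\subsection{Known results}
Besides standard facts we use the following.
\begin{enumerate}[(F1)]
\item $\Lambda_1(\mS^2)=8\pi$ and $\Lambda_1(\RP)=12\pi$ \cite{Her,LY}.
\item A non-constant weakly conformal harmonic map from a closed connected surface to $\mS^N$ has area at least $4\pi$. It is an embedding if its area is less than $8\pi$. This follows from the monotonicity formula, see also \cite{LY}.
\item For a closed Riemannian surface and a number $E_0$ there is an $m_0$ with the following property. Every harmonic map of energy at most $E_0$ from this surface to a sphere of any dimension spans a linear space of dimension at most $m_0$ \cite{KS}. (For a non-orientable surface one may pass to the double cover.)
\item A weakly harmonic $H^1$-map from a surface to a sphere is smooth \cite{Hel}.
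\item The normal Euler number $\eu$ of a closed connected surface $Y$ embedded in $\mS^4$ satisfies Whitney's congruence $\eu\equiv2\chi(Y)$ mod $4$, see \cite{Ma}.
\end{enumerate}

\subsection{Almost critical pairs}
A \emph{variation} of $(g,u)$ is a pair $\xi=(k,v)$ consisting of a symmetric $2$-tensor $k$ and a map $v:M\to\mR^{N+1}$. We put
$$\|\xi\|=\sup|k|_g+\sup|v|+\|dv\|_{L^2},\qquad F(\xi)=E\Bigl(g+k,\frac{u+v}{|u+v|}\Bigr).$$
Both are unchanged if $g$ and $k$ are multiplied by the same positive function. On $\{\|\xi\|\leq1/2\}$ the first three derivatives of $F$ are bounded in terms of $E(g,u)$. With $\alpha=\langle u,v\rangle$ one computes
\begin{align}
F'(0)\xi&=\int2\langle du,dv\rangle-2\alpha|du|^2-\bigl\langle k,du\otimes du-\tfrac12|du|^2g\bigr\rangle,\label{eq.first}\\
\tfrac12F''(0)(\xi,\xi)&=\int|dv|^2-4\alpha\langle du,dv\rangle+(4\alpha^2-|v|^2)|du|^2-|d\alpha|^2\quad\text{if }k=0.\label{eq.second}
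\end{align}

\begin{definition}
The pair $(g,u)$ is \emph{$\eta$-critical} if $\|F'(0)\|\leq\eta$ and if there is no $(N+2)$-dimensional space of variations on which $F''(0)(\xi,\xi)\leq-\eta\|\xi\|^2$. If these conditions are imposed only on variations with $k=0$, we say \emph{$\eta$-critical for fixed metric}.
\end{definition}

Second order conditions of this kind go back to Fang and Ghoussoub \cite{FG}. The following proof uses a device of Marques and Neves \cite{MN}.

\begin{lemma}\label{lem.deform}
For $\eta,E_0>0$ there is $\kappa>0$ with the following property. Let $(p_b)_{b\in B}$ be a family of pairs of energy at most $E_0$, with $\dim B=N+1$. Let $K\subset B\setminus\partial B$ be compact, and assume that no $p_b$ with $b\in K$ is $\eta$-critical. Then the family can be changed away from $\partial B$ so that the energy drops by at least $\kappa$ on $K$ and increases arbitrarily little elsewhere. The same holds for fixed metric, and then the metrics are not changed.
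\end{lemma}

\begin{proof}
We allow maps $w$ to $\mR^{N+1}\setminus\{0\}$, to which we assign the energy of $w/|w|$, and we normalize at the end. By the bounds on the derivatives of $F$ there is $R=R(\eta,E_0)<1/10$ with the following property. On the ball of radius $R$ around any $p_{b_0}$, $b_0\in K$, either the derivative of $E$ in a fixed unit direction $\xi$ is at most $-\eta/2$, or its second derivative is at most $-\frac\eta2\|\cdot\|^2$ on a fixed space $V$ of dimension $N+2$.

Put $s=R/(10(N+2))$. Cover $K$ by finitely many open sets $U\subset B\setminus\partial B$, on each of which the family stays within distance $s$ of such a center. We can arrange that each point lies in at most $N+2$ of them. Choose cut-off functions $\zeta_U$ with compact support in $U$ such that the sets $\{\zeta_U=1\}$ cover $K$.

We treat the sets $U$ one after the other, and always write $p_b$ for the current family. In the first case we replace $p_b$ by $p_b+s\zeta_U(b)\xi$. In the second case the strictly concave function $\xi\mapsto E(p_b+\xi)$ has a unique maximum point $m(b)$ on the closed ball of radius $R/2$ in $V$, and $m$ is continuous. As $\dim V>\dim B$, there is an arbitrarily small continuous map $\xi:U\to V$ with compact support such that $\xi\neq m$ on the support of $\zeta_U$. We replace $p_b$ by
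$$p_b+\xi(b)+s\zeta_U(b)\frac{\xi(b)-m(b)}{\|\xi(b)-m(b)\|}.$$
By concavity along the ray from $m(b)$, the last term lowers the energy by at least $\eta s^2\zeta_U^2/4$.

The norms belonging to intersecting sets $U$ differ by a factor of at most $2$. Hence the family always stays within $R/2$ of the relevant centers. The lemma follows with $\kappa=\eta s^2/8$.
\end{proof}

\subsection{Removal of singularities}
On the cylinder $\mS^1\times[0,L]$, a function that grows linearly from $0$ to $1$ has energy $2\pi/L$. The substitution $t=-\log r$ turns a punctured disk conformally into a half-infinite cylinder. So for a finite subset $S$ of a closed surface $Y$ there are cut-off functions $\zeta_L$ that vanish near $S$, tend to $1$ outside $S$, and whose energy tends to $0$.

\begin{lemma}\label{lem.rem}
A weakly harmonic map $u:Y\setminus S\to\mS^N$ of finite energy extends to a smooth harmonic map on $Y$. The index of $F''(0)$ at this map, on all variations or on those with $k=0$, is attained by variations vanishing near $S$.
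\end{lemma}

\begin{proof}
We have $\zeta_Lu\to u$ in $H^1(Y)$. Testing the equation with $\zeta_Lv$ shows that $u$ is weakly harmonic on $Y$, and (F4) applies. For any variation, $\zeta_L\xi\to\xi$ boundedly almost everywhere and $d(\zeta_Lv)\to dv$ in $L^2$. Thus $F''(0)(\zeta_L\xi,\zeta_L\xi)\to F''(0)(\xi,\xi)$.
\end{proof}

\section{Cylindrical blowups}\label{sec.cyl}

\subsection{Convention}
{\it In this section $M$ is closed and connected with $\chi(M)<0$. The pairs $(g_i,u_i)$ are $\eta_i$-critical for fixed metric, $\eta_i\to0$, and $E(g_i,u_i)\to W\in(0,\infty)$. We pass to subsequences without saying so.}

\subsection{Definition of the blowups}
A \emph{blowup} consists of a closed connected surface $(Y,g_Y)$, a finite set $S\subset Y$, and embeddings $\iota_i$ into $M$ of an exhausting sequence of compact domains in $Y\setminus S$, such that the classes $[\iota_i^*g_i]$ converge to $[g_Y]$ in $C^\infty_{\rm loc}(Y\setminus S)$. We suppress $\iota_i$ in the notation.

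We apply the collar theorem and Deligne--Mumford compactness to the hyperbolic metrics in $[g_i]$; see \cite[Section 2]{KM}, which includes non-orientable surfaces. They show that $M$ is covered by fixed compact subsets of finitely many blowups and by finitely many \emph{collars}. The collars are conformal to flat cylinders or M\"obius bands of fixed circumference whose lengths tend to $\infty$.

Any sequence of bands of length $1$ in a collar also lies in a compact subset of a blowup. This is one of the previous blowups if the bands stay near the boundary of the collar. It is $\RP$ if they stay near the core of a M\"obius band, and $\mS^2$ otherwise.

\subsection{The energy along long cylinders}
The next lemma replaces the spectral gap in \cite{AJ}.

\begin{lemma}\label{lem.two}
Let $\phi_i^1,\phi_i^2$ be functions with disjoint supports, whose suprema and energies are bounded uniformly in $i$. Then there is no $c>0$ such that both satisfy
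\begin{equation}\label{eq.unstable}
\int\phi_i^2|du_i|^2\geq\frac32\int|d\phi_i|^2+c
\end{equation}
for all large $i$.
\end{lemma}

\begin{proof}
We may assume that the functions are smooth. Let $\phi$ satisfy \eqref{eq.unstable}, and let $G$ be the left hand side. For $a\in\mR^{N+1}$ put $\beta=\langle a,u_i\rangle$ and $\xi=(0,\phi a)$. By \eqref{eq.second},
$$\tfrac12F''(0)(\xi,\xi)\leq-\tfrac13G|a|^2+\int2\beta^2|d\phi|^2+2\phi^2|d\beta|^2+4\phi^2\beta^2|du_i|^2.$$
The integral is a non-negative quadratic form in $a$ of trace at most $8G$. Hence it is at most $G|a|^2/6$ on a subspace of codimension at most $48$. On this subspace $F''(0)(\xi,\xi)\leq-c|a|^2/3$.

Two such functions with disjoint supports would give a space of dimension at least $2(N-47)\geq N+2$ on which $F''(0)\leq-c'\|\cdot\|^2$, with $c'>0$ independent of $i$. This contradicts $\eta_i\to0$.
\end{proof}

\begin{lemma}\label{lem.neck}
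Suppose that $M$ is divided into two parts by a bounded number of disjoint cylinders on which $[g_i]$ is uniformly equivalent to the class of $\mS^1\times[0,L_i]$, with $L_i\to\infty$. Then the smaller of the energies of $u_i$ on the two parts tends to $0$.
\end{lemma}

\begin{proof}
For each part take the function that is $1$ on it and decays linearly to $0$ on the adjacent third of each cylinder. These functions have energy $O(1/L_i)$, and Lemma~\ref{lem.two} applies.
\end{proof}

\subsection{The limit map}

\begin{proposition}\label{prop.limit}
There are a closed connected surface $(Y,g_Y)$ and a harmonic map $u:Y\to\mS^N$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $E(g_Y,u)=W$, $\fe_{g_i,u_i}\to\fe_{g_Y,u}$ and $[u_i]\to[u]$.
\item The form \eqref{eq.second} of $u$ has index at most $N+1$.
\item If $g_i=g$ for all $i$, then $(Y,g_Y)$ is $(M,g)$ or the round sphere.
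\item If the pairs are $\eta_i$-critical and $W\leq12\pi$, then $u$ embeds $Y$ conformally as a minimal surface of area $W/2$ and Morse index at most $N+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider any blowup. On $Y\setminus S$ the maps $u_i$ converge weakly in $H^1_{\rm loc}$ to a map $u$, and the measures $|d(u_i-u)|^2dv$ converge to a measure $\vartheta$. We control $\vartheta$ by stability, an idea taken from the work of Vinokurov, see \cite{Vi}. Let $\zeta\in C_c^\infty(Y\setminus S)$ and $\phi_i=\zeta|u_i-u|$. By approximation we may insert $v=\zeta^2(u_i-u)$ into \eqref{eq.first}. As $\langle u_i,u_i-u\rangle=|u_i-u|^2/2$, we obtain
$$\int\phi_i^2|du_i|^2\to2\int\zeta^2d\vartheta,\qquad\text{whereas}\qquad\limsup\int|d\phi_i|^2\leq\int\zeta^2d\vartheta.$$
So \eqref{eq.unstable} holds whenever $\int\zeta^2d\vartheta>0$. By Lemma~\ref{lem.two}, $\vartheta$ is supported in at most one point. Away from this point the convergence is strong in $H^1_{\rm loc}$. By \eqref{eq.first} and Lemma~\ref{lem.rem}, $u$ is a smooth harmonic map on $Y$.

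Now let $r_i\to0$ sufficiently slowly. The annuli with radii $r_i^2$ and $r_i$ around the points of $S$ and around the atom are long cylinders whose energy tends to $0$. Lemma~\ref{lem.neck} has two consequences: if $u$ is not constant then its energy is $W$, and if $\vartheta\neq0$ then the atom has mass $W$.

We claim that $u$ is not constant for some blowup. Suppose first that the energy tends to $0$ on compact subsets of all blowups. Then some collar carries a definite amount of energy, while the energy of its bands of length $1$ tends to $0$ uniformly. We can therefore find two long cylinders of vanishing energy in this collar which enclose half of its energy. This contradicts Lemma~\ref{lem.neck}.

Hence some blowup has a non-constant $u$ or an atom of mass $W$. If $g_i=g$, we take $(M,g)$ itself. In the case of an atom, choose among the coordinate disks near it that carry energy $W/2$ one of least radius, and rescale it to the unit disk. This gives a blowup with $Y=\mS^2$. Its limit energy measure is non-zero and has no atom of mass larger than $W/2$. Thus it has no atom, and the claim and (c) follow.

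For this blowup, the convergence is locally strong and the energy outside a large compact domain $K\subset Y\setminus S$ is small. So the energy measures converge. We can choose $K$ such that $u_i\to u$ also in $H^1(\partial K)$. Then the linear homotopy from $u_i$ to $u$ sweeps out a volume $o(1)$ over $K$ and an area $o(1)$ over $\partial K$. Hence $[u_i]\to[u]$, and (a) is proved.

Variations that vanish near $S$ can be transplanted to $M$. Their norms and the values of $F'(0)$ and $F''(0)$ converge. With Lemma~\ref{lem.rem} we obtain (b). Under the assumptions of (d), we obtain in the same way that $F'(0)=0$ and that $F''(0)$ has index at most $N+1$ on all variations. By \eqref{eq.first}, $u$ is weakly conformal, and by (F2) it is an embedding. We may take $g_Y$ to be the induced metric.

For a normal field $V$ let $g_t$ be the metric induced by $u_t=(u+tV)/|u+tV|$. Then $E(g_t,u_t)=2\Area(u_t)$. As $F'(0)=0$, the second variation of the area is $\frac12F''(0)(\xi,\xi)$, where $\xi=(\dot g_0,V)$ depends linearly on $V$. This proves (d).
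\end{proof}

\section{Minimal surfaces of small area and index}\label{sec.min}

In this section we show the following.

\begin{theorem}\label{theo.min}
Let $Y\subset\mS^N$ be a closed connected embedded minimal surface of area at most $6\pi$ and Morse index at most $N+1$. Then $\lambda_1(Y)=2$, and $Y$ lies in a great $4$-sphere. If $\chi(Y)$ is odd, then $Y$ is a projective plane of area $6\pi$.
\end{theorem}

\subsection{A formula for the area}
Let $x:Y\to\mS^N$ be a minimal immersion of a closed connected surface, so that $\Delta x=2x$. Let $(\phi_i)_{i\geq0}$ be an orthonormal basis of eigenfunctions with eigenvalues $0=\lambda_0<\lambda_1\leq\ldots$, and put
$$\mu_i=\lambda_i+1,\qquad T_{ij}=\Bigl|\int_Yx\,\phi_i\phi_j\Bigr|^2,\qquad c(\mu,\nu)=\frac{(\nu-\mu)^4}{\mu^2\nu^2}.$$
We have $(\Delta-\lambda_i)(x\phi_i)=2x\phi_i-2\nabla\phi_i$, and $\nabla\phi_i$ is pointwise orthogonal to $x$. Parseval's identity gives
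\begin{equation}\label{eq.sum}
\sum_jT_{ij}=1,\qquad\sum_jT_{ij}(\mu_j-\mu_i)=2,\qquad\sum_jT_{ij}(\mu_j-\mu_i)^2=4\mu_i.
\end{equation}
These sum rules, and the monotonicity in the next proof, are known from the theory of universal eigenvalue inequalities \cite{HS,EHI}. Here we keep the remainder term and integrate it.

\begin{lemma}\label{lem.area}
We have
$$\Area(Y)=\pi\sum_{i<j}T_{ij}\,c(\mu_i,\mu_j).$$
If $\Area(Y)\leq6\pi$, then the eigenvalue $2$ has multiplicity $m\leq8$.
\end{lemma}

\begin{proof}
Let $R(z)=\sum_i(z-\mu_i)_+^2$. By \eqref{eq.sum},
$$zR'-3R=\sum_{\mu_i<z}\bigl(2\mu_i(z-\mu_i)-(z-\mu_i)^2\bigr)=\frac12\sum_{\mu_i<z}\sum_jT_{ij}(\mu_j-\mu_i)(z-\mu_i)(\mu_j-z).$$
The terms with $\mu_j<z$ cancel by antisymmetry, and the others are non-negative. So $R/z^3$ is non-decreasing, and by Weyl's law its limit is $\Area(Y)/12\pi$. We divide by $z^4$ and integrate, using
$$\int_\mu^\nu(z-\mu)(\nu-z)\,z^{-4}\,dz=\frac{(\nu-\mu)^3}{6\mu^2\nu^2}.$$
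This gives the formula. If $\Area(Y)\leq6\pi$, then $64+36m\leq R(9)\leq9^3/2$.
\end{proof}

\subsection{The multiplicity of the first eigenvalue}
Lower bounds for the area in terms of $m$ were first obtained with the heat kernel by Cheng, Li and Yau \cite{CLY}. For $m=6$ we need a finer estimate.

\begin{proposition}\label{prop.mult}
If $\lambda_1(Y)=2$ has multiplicity $m\geq6$, then $\Area(Y)>6\pi$.
\end{proposition}

\begin{proof}
Write $d=\nu-\mu$, $s=1/\mu$ and $t=1/\nu$, and define
$$q(\mu,\nu)=4(d-2)s^2+2d\,s^3-d^2s^4.$$
By \eqref{eq.sum} we have $\sum_jT_{ij}q(\mu_i,\mu_j)=0$ and $\sum_jT_{ij}|q(\mu_i,\mu_j)|=O(\mu_i^{-3/2})$. In particular, the double sums below converge absolutely. Using $d\,st=s-t$ one checks that
$$c(\mu,\nu)-q(\mu,\nu)-q(\nu,\mu)=\bigl(d^2st-2s-2t\bigr)^2+d^2(s-t)^2(s^2+t^2)\geq0.$$
Moreover $q(\mu,\mu)<0$. We also have $\mu_0=1$ and $\mu_1=\ldots=\mu_m=3$, and $T_{0j}=0$ unless $1\leq j\leq m$. Therefore
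$$\sum_{m<i<j}T_{ij}c(\mu_i,\mu_j)\geq\sum_{i,j>m}T_{ij}q(\mu_j,\mu_i)=-\sum_{1\leq i\leq m<j}T_{ij}q(\mu_j,3).$$
Put $d_j=\mu_j-3$. The terms with $i=0$ in Lemma~\ref{lem.area} add up to $c(1,3)=16/9$. We obtain
$$\frac{\Area(Y)}\pi\geq\frac{16}9+\sum_{1\leq i\leq m<j}T_{ij}\,d_j\,\psi(d_j),$$
where
$$\psi(d)=\frac{d^3}{9(d+3)^2}+\frac{4(d+2)}{d(d+3)^2}+\frac2{(d+3)^3}+\frac d{(d+3)^4}.$$

The function $\psi$ is convex on $(0,\infty)$. Indeed, the first term has second derivative $6d/(d+3)^4$. The second is a product of positive decreasing convex functions. The last two add up to the convex function $3(d+3)^{-3}-3(d+3)^{-4}$.

Summing \eqref{eq.sum} over $1\leq i\leq m$ gives
$$\sum_{1\leq i\leq m<j}T_{ij}d_j=2m+2,\qquad\sum_{1\leq i\leq m<j}T_{ij}d_j^2=12m-4.$$
By Jensen's inequality,
$$\frac{\Area(Y)}\pi\geq\frac{16}9+(2m+2)\,\psi\Bigl(\frac{6m-2}{m+1}\Bigr).$$
For $m=6$ we have
$$\psi\Bigl(\frac{34}7\Bigr)=\frac{39304}{190575}+\frac{9408}{102850}+\frac{686}{166375}+\frac{11662}{9150625}>0.303,$$
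and $16/9+14\cdot0.303>6$. For $m\geq7$ the argument of $\psi$ lies in $[5,6]$. There $\psi\geq\frac{125}{576}+\frac{32}{486}>0.28$, and $16/9+16\cdot0.28>6$.
\end{proof}

\subsection{Harmonic spinors}
Now let $Y\subset\mS^4$ be minimal, with position vector $x$, second fundamental form $A$ and shape operators $A_\nu$. The second variation of the area in the direction of a normal field $V$ is $Q(V)-2\int|V|^2$, where
$$Q(V)=\int_Y|\nabla^\perp V|^2-|A_V|^2.$$
For $a\in\mR^5$ the normal part $a^\perp$ lies in the null space of $Q$ \cite{Si}. If $a\neq0$ and $a^\perp\equiv0$, then $f=\langle a,x\rangle$ is a non-zero solution of $\nabla^2f=-fg$. By Obata's theorem $Y$ is then a unit sphere. This last remark holds in any codimension.

On orientable surfaces one can rotate the fields $a^\perp$ by a right angle and average $Q$ over them, following Micallef \cite{Mi}; see \cite{Ur,KW} for index bounds in $\mS^3$ and $\mS^4$. On non-orientable surfaces this rotation does not exist, and we use spinors instead.

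Let $\mR^5$ act on $\mC^4$ by Hermitian matrices with $v\cdot v=|v|^2$. The trivial bundle $Y\times\mC^4$ splits into the eigenbundles $S^\pm$ of $x$. Let $\partial$ be the trivial connection. For a local orthonormal tangent frame $e_1,e_2$ we define skew-Hermitian endomorphisms and a connection by
$$\fa_i=\frac12\sum_jA(e_i,e_j)\cdot e_j,\qquad\fb_i=\frac12\,e_i\cdot x,\qquad\nabla_i=\partial_i-\fa_i-\fb_i.$$
This is the spin connection of the direct sum $TY\oplus NY\oplus\mR x$. Both $\nabla$ and $\fa_i$ preserve $S^\pm$, whereas $\fb_i$ exchanges them. The Dirac operator $D=\sum e_i\cdot\nabla_i$ is skew-adjoint and maps sections of $S^\pm$ to sections of $S^\mp$. No orientation of $Y$ is needed.

For a section $\sigma$ of $S^+$ or of $S^-$ and for $\tau\in\mC^4$, we define a normal field $V_\tau$ by
$$\langle V_\tau,\nu\rangle=\Rea\langle\nu\cdot\sigma,\tau\rangle\qquad\text{for all }\nu\in NY.$$

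\begin{lemma}\label{lem.spinor}
If $\tau$ runs through a real orthonormal basis of $\mC^4$, then
$$\sum_\tau Q(V_\tau)=2\int_Y|D\sigma|^2.$$
\end{lemma}

\begin{proof}
Let $\nu_1,\nu_2$ be an orthonormal normal frame that is parallel at a given point. At this point $\sum_\tau|A_{V_\tau}|^2=|A|^2|\sigma|^2$ and
$$\sum_\tau|\nabla^\perp V_\tau|^2=\sum_{i,l}\bigl|\nu_l\cdot\partial_i\sigma-(A_{\nu_l}e_i)\cdot\sigma\bigr|^2=2|\partial\sigma|^2-4\Rea\langle\partial\sigma,\fa\sigma\rangle+|A|^2|\sigma|^2.$$
As $\nabla\sigma$ is orthogonal to $\fb\sigma$, this yields
$$\sum_\tau Q(V_\tau)=2\int|\nabla\sigma+\fb\sigma|^2-|\fa\sigma|^2=2\int|\nabla\sigma|^2+\tfrac12|\sigma|^2-|\fa\sigma|^2.$$

On the other hand $\int|D\sigma|^2=\int|\nabla\sigma|^2-\langle e_1e_2R_{12}\sigma,\sigma\rangle$, where $R$ is the curvature of $\nabla$. The flatness of $\partial$, the Codazzi equation and the symmetry of $A$ give
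$$R_{12}=-[\fa_1,\fa_2]-[\fb_1,\fb_2].$$
We have $e_1e_2[\fb_1,\fb_2]=\frac12$. By minimality $\sum e_i\fa_i=0$, that is, $\fa_2=e_1e_2\fa_1$. Since $e_1e_2$ anticommutes with $\fa_1$, it follows that $e_1e_2[\fa_1,\fa_2]=\fa_1^2+\fa_2^2$. Hence $\int|D\sigma|^2=\int|\nabla\sigma|^2+\frac12|\sigma|^2-|\fa\sigma|^2$.
\end{proof}

\begin{proposition}\label{prop.four}
Let $Y\subset\mS^4$ be a closed connected embedded minimal surface of odd Euler characteristic and index at most $5$. Then $Y$ is a projective plane of area $6\pi$.
\end{proposition}

\begin{proof}
The fields $a^\perp$ form a $5$-dimensional space of eigensections of the Jacobi operator with eigenvalue $-2$. So there is no other negative eigenvalue. Hence $Q\geq0$, and $Q$ vanishes only on the fields $a^\perp$.

Let $X$ be the orientation cover of $Y$. Its normal bundle is oriented and has degree $2\eu$, and $\eu\equiv2$ mod $4$ by (F5). On $X$, the operator $D$ is the Dirac operator twisted by the spinor bundle of $NX$, whose two halves have degrees $\pm\eu$. The grading by $x$ is, up to sign, the product of the tangential and the normal chirality. By Riemann--Roch, $D:\Gamma(S^+)\to\Gamma(S^-)$ has index $\pm2\eu$ on $X$, and thus index $\pm\eu\neq0$ on $Y$.

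So there is a section $\sigma\neq0$ of one of the two bundles over $Y$, say of $S^-$, with $D\sigma=0$. Its two components on $X$ are holomorphic or antiholomorphic sections of line bundles. Therefore $\sigma$ has only finitely many zeros.

By Lemma~\ref{lem.spinor} each $V_\tau$ is of the form $a^\perp$. In other words, there is a constant real linear map $\Phi:\mR^5\to\mC^4$ such that
$$\nu\cdot\sigma=\Phi\nu\qquad\text{for all }\nu\in NY.$$
We differentiate in a tangent direction $v$ and obtain
$$\nu\cdot\partial_v\sigma=(A_\nu v)\cdot\sigma-\Phi(A_\nu v).$$
The $S^-$-component of the left hand side is $\frac12\nu\cdot v\cdot x\cdot\sigma$. At each point there is thus a linear map $\Psi:TY\to S^-$ with
$$|\Psi(A_\nu v)|=\tfrac12|\sigma|\,|\nu|\,|v|\qquad\text{for all $\nu$ and $v$.}$$
Each $A_\nu$ is symmetric and trace-free, so it multiplies lengths by $|A_\nu|/\sqrt2$. Where $\sigma\neq0$ we conclude that $A\neq0$ and $|A_\nu|^2=\frac12|A|^2|\nu|^2$.

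By the equations of Ricci and Gauss, the normal curvature and the Gauss curvature now satisfy $|K^\perp|=\frac12|A|^2=1-K$. As $K^\perp$ has only finitely many zeros on $X$, we can orient $\mS^4$ so that $K^\perp\geq0$. Then $\eu\geq2$, and integration gives
\begin{equation}\label{eq.super}
\Area(Y)=2\pi\bigl(\chi(Y)+\eu\bigr).
\end{equation}
The integer $\chi(Y)+\eu$ is odd, so (F2) implies $\chi(Y)+\eu\geq3$.

We finish as in the computation of the index of superminimal surfaces in \cite{MU}. Let $J$ denote the rotation by a right angle in $TX$ and in $NX$. Then
$$Q(V)=\int|\nabla^\perp V|^2-K^\perp|V|^2=\int\bigl|\nabla^\perp_{e_1}V+J\nabla^\perp_{Je_1}V\bigr|^2.$$
The Cauchy--Riemann operator on the right descends to $Y$, because both rotations change sign under the deck transformation. By Riemann--Roch its real index on $Y$ is $2\eu+\chi(Y)$. Hence $2\eu+\chi(Y)\leq5$. This forces $\eu=2$ and $\chi(Y)=1$, and \eqref{eq.super} gives the area.
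\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.min}]
By Lemma~\ref{lem.area}, $Y$ spans a linear space of dimension at most $8$. In each constant direction orthogonal to this space, the Jacobi operator is $\Delta-2$. If $\lambda_1<2$, then the index is at least $2(N-7)>N+1$. So $\lambda_1=2$, and $Y$ lies in a great $4$-sphere by Proposition~\ref{prop.mult}. The remaining $N-4$ directions contribute $N-4$ to the index. Hence the index in $\mS^4$ is at most $5$, and Proposition~\ref{prop.four} applies.
\end{proof}

\section{Families of small area}

We now define an invariant of $N$-dimensional families of maps whose areas are at most slightly larger than $4\pi$. It is a variant of the Pontryagin--Thom construction. In this section the domain of a map may be any closed surface.

\subsection{Maps close to a great sphere}
Let $u$ be a map to $\mS^N$ with $\Area(u)\leq5\pi$. Let $s_1\geq\ldots\geq s_{N+1}$ be the eigenvalues of $\int y\otimes y\,d\fm_u$. If $s_3>s_4$, then the eigenvectors of $s_1,s_2,s_3$ span a $3$-plane $P=P(u)$. Writing $y'$ for the component of $y$ in $P^\perp$, we put
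$$h(u)=\int|y'|^2d\fm_u=s_4+\ldots+s_{N+1},\qquad o(u)=\int y'\,d\fm_u\in P^\perp.$$

The projection of $[u]$ to $P$ bounds a unique subset $\Omega$ of the unit ball of $P$. It consists of the points of odd winding number, and it depends continuously in $L^1$ on $P$ and $[u]$. In the ball of radius $\sqrt{1-t^2}$ its perimeter is at most $h/t^2$. If $h$ is small, the relative isoperimetric inequality shows that $\Omega$ is almost empty or almost the whole ball. In the second case $s_3>2$, by lower semicontinuity of the perimeter, since a great sphere has $s_3=4\pi/3$.

For small $\delta>0$ let $\cU$ be the set of those $u$ for which $s_3\geq1$, $h\leq\delta$, and $\Omega$ fills more than half of the ball. By the previous remarks, $\cU$ is closed and $\cU\cap\{h<\delta\}$ is open among maps of area at most $5\pi$, with respect to convergence of $(\fm_u,[u])$.

The next lemma is a version of White's local minimax property \cite{Wh}.

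\begin{lemma}\label{lem.local}
For every sufficiently small $\delta$ there is $\ep\in(0,\pi)$ such that each $u\in\cU$ with $h(u)=\delta$ and $o(u)=0$ has area larger than $4\pi+\ep$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such maps with $h=\delta\to0$ and with areas at most $4\pi+o(h)$. We omit the index of the sequence and write $u=(p,w):M\to P\oplus P^\perp$ with $P=\mR^3$. After an arbitrarily small perturbation $u$ is an immersion, and we use the induced metric on $M$. Up to errors $o(h)$ we have
\begin{equation}\label{eq.orth}
\int|w|^2=h,\qquad\int w=0,\qquad\int w\otimes p=0.
\end{equation}
We fix a small $\tau>0$. Constants $C$ do not depend on $\tau$, but the symbols $O$ and $o$ may.

For $t\in[\tau/2,\tau]$ let $M_t=\{|w|\leq t\}$ and $\Theta=p/|p|:M_t\to\mS^2$. Let $Z_t$ be the set of $y\in\mS^2$ with an even number of preimages in $M_t$. For almost all $(t,y)$, this means that $\sqrt{1-t^2}\,y\notin\Omega$. By the relative isoperimetric inequality and the coarea formula, we can choose a regular value $t$ such that
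$$|Z_t|=O(h^{3/2}),\qquad{\rm length}(\partial M_t)=O(h).$$
Put $\beta=\Area(M\setminus M_t)$, $D_0=\frac12\int_{M_t}|dw|^2$ and $h_0=\int_{M_t}|w|^2$. The Jacobian $J_\Theta\geq0$ satisfies
$$J_\Theta\leq\tfrac12|d\Theta|^2\leq\frac{1-\frac12|dw|^2}{1-|w|^2}\leq1-\tfrac12|dw|^2+(1+2\tau^2)|w|^2,$$
and its integral is at least $4\pi-|Z_t|$. Hence
\begin{equation}\label{eq.loc1}
\beta+D_0\leq(1+2\tau^2)h_0+o(h).
\end{equation}
The same inequalities show that the integrals of $|1-J_\Theta|$ and of $\frac12|d\Theta|^2-J_\Theta$ are at most $Ch$, and so is the area of the set on which $\Theta$ is not injective.

Let $G$ be the open set of interior points of $M_t$ which are the only preimage of their image, and at which both singular values of $d\Theta$ differ from $1$ by less than $\sqrt\tau$. Then
\begin{equation}\label{eq.bad}
\Area(M_t\setminus G)\leq Ch/\tau,\qquad|\mS^2\setminus\Theta(G)|=O(h).
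\end{equation}

We now transfer $w$ to $\mS^2$. For a component $f$ of $w$, let $A_s$ be the set of points with an odd number of preimages in $M_t\cap\{f>s\}$, and put $\bar f=-1+\int_{-1}^1\mathbf 1_{A_s}ds$. This defines a bounded map $\bar w$ that equals $w\circ\Theta^{-1}$ on $\Theta(G)$. The boundary of $A_s$ lies in the image of $\{f=s\}\cup\partial M_t$. By the coarea formula $\bar w$ has bounded variation, and
$$|d\bar w|\bigl(\mS^2\setminus\Theta(G)\bigr)=O(h),\qquad\int_{\Theta(G)}|d\bar w|^2\leq2(1+C\sqrt\tau)D_0.$$
From \eqref{eq.orth}, \eqref{eq.bad}, the bound on $\int|1-J_\Theta|$ and $|\Theta-p|\leq|w|^2$ we get $\int\bar w=O(h)$ and $\int\bar w\otimes y=O(h)$.

Thus the derivative of $v=\bar w/\sqrt h$ is the sum of a part bounded in $L^2$ and of a measure whose mass tends to $0$. Divide $\mS^2$ into small cells $\Delta$ of uniform shape. By the Sobolev--Poincar\'e inequality, the squared $L^2$-distance from $v$ to its cellwise mean is at most $C\,|dv|(\mS^2)\max_\Delta|dv|(\Delta)$. Hence a subsequence of the maps $v$ converges in $L^2$. The limit $v_\infty$ lies in $H^1$, and $\int|dv_\infty|^2\leq\liminf\int_{\Theta(G)}|dv|^2$. It is orthogonal to the spherical harmonics of degree $0$ and $1$, so $6\int|v_\infty|^2\leq\int|dv_\infty|^2$. Together with \eqref{eq.bad} and $|w|\leq\tau$ on $M_t$, this gives
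$$h_0\leq\tfrac13D_0+C\sqrt\tau\,h+o(h).$$
Inserting this into \eqref{eq.loc1}, we see that $\beta$, $D_0$ and $h_0$ are at most $C\sqrt\tau\,h+o(h)$. As $h\leq h_0+\beta+o(h)$, this is a contradiction for small $\tau$.
\end{proof}

\subsection{The invariant}
From now on $\delta$ and $\ep$ are fixed as in Lemma~\ref{lem.local}. Let $(u_b)$ be a family of maps of area at most $4\pi+\ep$. On the open set where $u_b\in\cU$ and $h(u_b)<\delta$, the spaces $P(u_b)^\perp$ form a vector bundle of rank $N-2$, and $o(u_b)$ is a section. By Lemma~\ref{lem.local} its zero set is compact.

\begin{definition}
If the parameter manifold is closed of dimension $N$, then a generic small perturbation of this section vanishes on a closed surface. We denote its Euler characteristic mod $2$ by $\omega$.
\end{definition}

Cobordant surfaces have the same Euler characteristic mod $2$, so $\omega$ is well defined. For the same reason, $\omega=0$ if the family extends with the same area bound over a compact $(N+1)$-manifold. Furthermore, $\omega$ depends only on the map $b\mapsto(\fm_{u_b},[u_b])$, and it is unchanged by sufficiently small uniform perturbations of this map.

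\begin{lemma}\label{lem.moebius}
Let $Y\subset\mS^N$ be a closed embedded surface. For $\rho$ close to $1$, the surfaces $\gamma_zY$ with $|z|=\rho$ have area less than $4\pi+\ep/2$, and this family has $\omega=\chi(Y)$ mod $2$.
\end{lemma}

\begin{proof}
Put $r=1-\rho$. If the distance from $z/\rho$ to $Y$ is at least $Kr$, then $\Area(\gamma_zY)\leq C/K^2$. For a large fixed $K$ these surfaces are not in $\cU$.

In the remaining case $z/\rho=\exp_y(r\nu)$ with $y\in Y$, $\nu\in N_yY$ and $|\nu|\leq K$. As $r\to0$, the point $\gamma_z(\exp^Y_y(r\xi))$ converges to
$$\frac{2(\xi+y-\nu)}{1+|\xi|^2+|\nu|^2}-y,$$
smoothly for bounded $\xi\in T_yY$, and the rest of $Y$ contributes little area. Hence $\gamma_zY$ converges to a round sphere, as a measure and as a cycle, uniformly in $(y,\nu)$. This sphere is parallel to $T_yY\oplus\mR(y-\nu)$. It has radius $R=(1+|\nu|^2)^{-1/2}$ and center $-R^2(\nu+|\nu|^2y)$. The area bound follows.

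The numbers $s_j$ of the limit sphere are $\frac{4\pi}3R^4$ (three times), $4\pi R^2(1-R^2)$ and zeros. So it lies in $\cU$ exactly if $|\nu|\leq\nu_0$, for some small $\nu_0>0$, and $h<\delta$ if $|\nu|<\nu_0$. In this range $P=T_yY\oplus\mR(y-\nu)$ and $o=-4\pi R^4(\nu+|\nu|^2y)$.

For small $r$, all zeros of the section thus lie in the interior of the disk bundle $\{|\nu|\leq\nu_0/2\}$. There the orthogonal projection identifies $P^\perp$ with $N_yY$, and the section is homotopic to $-\nu$ without zeros on the boundary. The section $-\nu$ vanishes transversally along $Y$.
\end{proof}

\section{Proof of the main theorem}

\subsection{A min-max version of the main theorem}
By (F1) we may assume that $\chi(M)$ is odd and negative. We call a family of pairs $(g_b,u_b)_{b\in B}$ on $M$ \emph{admissible} if $\dim B=N+1$ and if its restriction to $\partial B$ has energy at most $8\pi+\ep$ and satisfies $\omega=1$. We define
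$$W=\inf\max_{b\in B}E(g_b,u_b),$$
where the infimum is taken over all admissible families. We define $W(g)$ in the same way, using only families with $g_b=g$ for all $b$.

By Nash's theorem there is a conformal embedding $f$ of $(M,g)$ into a sphere $\mS^{N_0}$. Let $N\geq N_0$. By Lemma~\ref{lem.moebius} the family $(g,\gamma_zf)_{|z|\leq\rho}$ is admissible for $\rho$ close to $1$. Its energies are bounded by a number $E_0$ that depends only on the quadratic area growth of $f(M)$, and not on $N$ or $\rho$. On the other hand, $\omega=1$ implies that every admissible family contains a map of area larger than $4\pi+\ep$. Thus
\begin{equation}\label{eq.widths}
8\pi+2\ep\leq W\leq W(g)\leq E_0.
\end{equation}

\begin{theorem}\label{theo.strong}
If $N$ is sufficiently large, then
$$W\geq12\pi\qquad\text{and}\qquad12\pi<W(g)\leq\Lambda_1(M,[g]).$$
\end{theorem}

Theorem~\ref{theo.main} is an immediate consequence. We start the proof with a standard observation.

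\begin{lemma}\label{lem.PS}
Consider a sequence of admissible families whose maximal energies tend to $W$. Then the families of a subsequence contain $\eta_i$-critical pairs, with $\eta_i\to0$, whose energies tend to $W$. The same holds for $W(g)$ and fixed metric.
\end{lemma}

\begin{proof}
Otherwise there is $\eta\in(0,\ep)$ such that, for all but finitely many of the families, the set $K=\{E\geq W-\eta\}$ contains no $\eta$-critical pair. By \eqref{eq.widths} this set does not meet $\partial B$. Lemma~\ref{lem.deform} then produces an admissible family with maximal energy less than $W$, which is impossible.
\end{proof}

\subsection{The upper bound in Theorem~\ref{theo.strong}}
By Lemma~\ref{lem.PS} and Proposition~\ref{prop.limit} there is a harmonic map $u$ of energy $W(g)$ and index at most $N+1$, defined on $(Y,g_Y)=(M,g)$ or on $\mS^2$. By (F3) it spans a space of dimension at most $m_0$, where $m_0$ does not depend on $N$. We choose $N\geq2m_0$.

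For a unit vector $a$ orthogonal to this space, the value of \eqref{eq.second} on $v=\phi a$ is
$$\int|d\phi|^2-|du|^2\phi^2.$$
Since $2(N+1-m_0)>N+1$, this form in $\phi$ has index at most $1$. Therefore the metrics $(|du|^2+t)g_Y$ satisfy $\liminf_{t\to0}\lambda_1\geq1$, and their areas tend to $W(g)$. Hence $W(g)\leq\Lambda_1(Y,[g_Y])$. The sphere is excluded by (F1) and \eqref{eq.widths}, and we obtain
$$W(g)\leq\Lambda_1(M,[g]).$$

\subsection{The lower bound in Theorem~\ref{theo.strong}}
Assume that $W\leq12\pi$. We will show that $W=12\pi$.

We measure the distance between pairs $p=(g',u)$ by the bounded Lipschitz distance of the measures $\fe_{g',u}$ plus the flat distance of the cycles $[u]$. An embedded surface is regarded as a pair by means of its induced metric. If pairs converge to an embedded surface, then their area measures converge as well, because $2\fm_u\leq\fe_{g',u}$ and because mass is lower semicontinuous.

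Let $\cC$ be the set of limits of sequences of $\eta_i$-critical pairs on $M$ with $\eta_i\to0$ and with energies tending to $W$. By Proposition~\ref{prop.limit} it consists of embedded minimal surfaces of area $W/2$ and index at most $N+1$. It is non-empty by Lemma~\ref{lem.PS}, and compact by a diagonal argument. As the conformal classes may degenerate, these surfaces need not be diffeomorphic to $M$.

\begin{lemma}\label{lem.odd}
Some surface in $\cC$ has odd Euler characteristic.
\end{lemma}

\begin{proof}
Suppose that $\chi(Y)$ is even for all $Y\in\cC$. For a pair $p=(g',u)$ we write $\gamma_zp=(g',\gamma_zu)$ and
$$e_p(z)=E(\gamma_zp)=\int\Bigl(\frac{1-|z|^2}{|y-z|^2}\Bigr)^2d\fe_p(y),\qquad v(p)=\nabla e_p(0).$$
For $Y\in\cC$, the conformal invariance of $\int(1+|H|^2)$ gives the well-known formula
$$e_Y(z)=W-8\int_Y\frac{|z^\perp|^2}{|y-z|^4}.$$
As $\Area(Y)>4\pi$, the field $z^\perp$ does not vanish identically for $z\neq0$. So $e_Y(z)\leq W-2c|z|^2$ for some $c>0$.

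If $p$ is close to $Y$, then $e_p$ is close to $e_Y$ in $C^2$ on compact subsets of the open unit ball. We combine this with Lemma~\ref{lem.moebius} and the compactness of $\cC$. We find $r,c>0$ such that every pair $p$ within distance $2r$ of $\cC$ has energy larger than $8\pi+\ep$ and admits a radius $\rho(p)\in(1/2,1)$ with the following properties:
\begin{enumerate}[(i)]
\item $e_p(z)\leq E(p)+\langle v(p),z\rangle-c|z|^2$ for $|z|\leq\rho(p)$;
\item the family $(\gamma_zp)_{|z|=\rho(p)}$ has energy at most $8\pi+\ep$ and satisfies $\omega=0$.
\end{enumerate}

Let $\kappa>0$, and let $(p_b)_{b\in B}$ be an admissible family of energy at most $W+\kappa$. Choose a continuous function $\zeta:B\to[0,1]$ that is $1$ where ${\rm dist}(p_b,\cC)\leq r$ and $0$ where ${\rm dist}(p_b,\cC)\geq2r$. It vanishes on $\partial B$. Choose a smooth map $\tilde v:B\to\mR^{N+1}$ with non-degenerate zeros and with $|\tilde v(b)-v(p_b)|\leq\kappa$. We replace $p_b$ by $\gamma_{z(b)}p_b$, where
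$$z(b)=-\frac{\zeta(b)}2\,\frac{\tilde v(b)}{|\tilde v(b)|},$$
and where $z(b)=0$ if $\zeta(b)=0$. This is continuous except at the finitely many zeros $b_j$ of $\tilde v$ with $\zeta(b_j)>0$.

We replace each $b_j$ by its sphere of directions. The map $z$ extends to a diffeomorphism from this sphere onto $\{|z|=\zeta(b_j)/2\}$. Along it we attach the shell
$$\{\zeta(b_j)/2\leq|z|\leq\rho(p_{b_j})\},$$
carrying the family $\gamma_zp_{b_j}$. By (ii) the new boundary spheres do not change $\omega$. Hence the resulting family is admissible.

Each of its members has the form $\gamma_zp_b$, and by (i) its energy is at most $W+2\kappa-c|z|^2$. Moreover, $|z|\geq1/2$ whenever ${\rm dist}(p_b,\cC)\leq r$. We let $\kappa\to0$ and apply Lemma~\ref{lem.PS}. It yields $\eta_i$-critical members whose energies tend to $W$. For these members $z\to0$, so their distance from $\cC$ is eventually at least $r/2$. But by Proposition~\ref{prop.limit} a subsequence converges to an element of $\cC$. This is a contradiction.
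\end{proof}

By Theorem~\ref{theo.min} the surface given by Lemma~\ref{lem.odd} has area $6\pi$. Hence $W=12\pi$ under our assumption, and $W\geq12\pi$ in every case.

\subsection{The strict inequality in Theorem~\ref{theo.strong}}
Suppose that $W(g)=12\pi$. Then $W=W(g)$, so there are admissible families with the fixed metric $g$ whose maximal energies tend to $W$. By the first part of Lemma~\ref{lem.PS}, they contain pairs $(g,u_i)$ that are $\eta_i$-critical with respect to all variations, and whose energies tend to $12\pi$.

By Proposition~\ref{prop.limit}\,(c) and (d), either $\mS^2$ or $M$ embeds as a minimal surface of area $6\pi$ and index at most $N+1$. We apply Theorem~\ref{theo.min}. In the first case $\lambda_1=2$, which contradicts (F1). In the second case $M=\RP$, which contradicts $\chi(M)<0$. Hence $W(g)>12\pi$, and Theorem~\ref{theo.strong} is proved.\qed

\end{document}
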